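\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\qedsymbol}{q.e.d.}
\numberwithin{equation}{section}
\newcommand{\bG}{\mathbf G}\newcommand{\bH}{\mathbf H}
\newcommand{\bA}{\mathbf A}\newcommand{\bB}{\mathbf B}
\newcommand{\bS}{\mathbf S}\newcommand{\bT}{\mathbf T}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}
\newcommand{\Bd}{\mathfrak B}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\dist}{dist}

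\title{Local integrability of tempered spherical characters\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

The subject of this paper is the regularity of spherical characters of symmetric pairs $(G,H)$ over a non-Archimedean local field $F$. An $H$-invariant linear form on an admissible representation of $G$, together with one on the contragredient, defines an $H$-biinvariant distribution on $G$. The problem is to decide whether this distribution is a locally integrable function. We are mainly interested in fields of positive characteristic, and we work on the Bruhat--Tits building of $G$.

In characteristic zero Harish-Chandra proved that ordinary characters are locally integrable \cite{HC3}. Rader and Rallis \cite{RR} developed the corresponding germ expansions for symmetric pairs and showed that local integrability can fail, so that a hypothesis on the pair is needed. Positive results are due to Hakim \cite{Ha} for Galois pairs and to Guo \cite{Gu} and Xue \cite{Xu} for forms of $(\mathbf{GL}_{2n},\mathbf{GL}_n\times\mathbf{GL}_n)$. These pairs belong to Sekiguchi's list of nice pairs \cite{Se}. The proofs descend to the Lie algebra and assume characteristic zero. In positive characteristic there is no exponential map, and inseparable elements occur. For ordinary characters these difficulties were studied by Lemaire \cite{Le} for $\mathbf{GL}_n$ and by Cluckers, Gordon and Halupczok \cite{CGH} in large characteristic. If tempered matrix coefficients are integrable over $H$, an argument of Ichino and Zhang \cite{IZ} expresses the spherical character by an absolutely convergent integral over $H\times H$. For Galois pairs and for linear periods that integrability fails in general, and we know of no earlier treatment of these pairs in positive characteristic.

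We prove local integrability for all \emph{tempered} spherical characters, the ones which are relevant for the Plancherel formula of $H\backslash G$. The result holds for the Galois pair of an arbitrary reductive group in every characteristic, and for the classical pairs of Sekiguchi's list in every characteristic other than two. There is no condition on the residue characteristic or on ramification. Both cases follow from theorem \ref{thmMain}, whose hypothesis is a condition on the cocharacters of $H$. Our method does not reach non-tempered linear forms, and we have not checked the hypothesis for the exceptional pairs of the list.

Section 1 introduces the hypothesis and verifies it for the pairs above. In section 2 we recall the function $\Xi$ and define tempered spherical characters.

Section 3 contains the geometry. We use the groups of Schneider and Stuhler \cite{SS} and the support projections of Meyer and Solleveld \cite{MS1}, who applied them to ordinary characters in \cite{MS2}. They provide locally constant functions $\Theta_n$ which approximate the spherical character.

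After two analytic lemmas in section 4 we prove the theorem in section 5. A quantitative form of Harish-Chandra's submersion principle \cite{HC2} shows that $\Theta_{n+1}-\Theta_n$ is supported exponentially close to the singular set. The idea of truncating at a radius which depends on the distance to the singular set is taken from \cite{HC1}. We then bound $\Theta_n$ by a truncation of the integral of Ichino and Zhang. This integral diverges only polynomially. In the directions in which it diverges, its integrand is invariant under open subgroups of two parabolic subgroups, and this prevents it from concentrating near the singular set. The results are collected in section 6.

\section*{General notation}

\begin{enumerate}
\item The field $F$ has valuation ring $o_F$, uniformiser $\varpi$ and a residue field with $q$ elements. We put $|\varpi|=q^{-1}$, and logarithms have base $q$.
\item Algebraic groups are written $\bG,\bH,\ldots$, their groups of $F$-points $G,H,\ldots$, and their Lie algebras $\g,\h,\ldots$. An element of $\bG$ is a point over an algebraic closure $\bar F$.
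\item For a cocharacter $\mu$ of a connected reductive group, $\bQ(\mu)$ is the parabolic subgroup of all $x$ for which $\lim_{t\to0}\mu(t)x\mu(t)^{-1}$ exists.
\item The Haar probability measure of a compact group $U$ is denoted by $e_U$. We use the same symbol for its action on a representation. Representations are complex.
\item The letters $C,c,d$ denote positive constants which may change from line to line, and $A\ll B$ means $A\leq CB$. Constants may depend on all objects which have been fixed.
\end{enumerate}

\section{Symmetric pairs}

\subsection{First definitions}

\begin{assumption}\label{assPair}
We fix a connected reductive $F$-group $\bG$, an $F$-involution $\theta$ of $\bG$ and an open $F$-subgroup $\bH$ of $\bG^\theta$. If $F$ has characteristic two we require a \emph{Galois pair}. This means that $\bG=\Res_{E|F}\bH_E$ for a connected reductive $\bH$ and a separable quadratic extension $E|F$, and that $\theta$ is the Galois involution.
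\end{assumption}

The group $\bH$ is smooth with reductive identity component, and $\h=\g^\theta$. The map
\[\tau(g):=\theta(g)^{-1}g\]
induces an isomorphism from $\bG^\theta\backslash\bG$ onto a closed subvariety $\mathbf X$ of $\bG$. For characteristic different from two see \cite[\S\S1, 2]{Ri}. For a Galois pair it is clear, since over $\bar F$ we get $\bH\times\bH$ with the exchange of the factors.

\begin{remark}\label{remProper}
The orbit maps from $\bG$ to $\mathbf X$ are smooth. Thus all $G$-orbits in $\mathbf X(F)$ are open, hence closed, and $\tau$ is an open map from $G$ onto one of them. Since $H$ has finite index in $G^\theta$, the preimage under $\tau$ of a compact set is contained in $H\Omega$ for some compact $\Omega\subseteq G$.
\end{remark}

\begin{definition}
For a cocharacter $\mu$ of $\bG$ let $\rho_\g(\mu)$ be the sum of the positive weights of $\mu$ on $\g$, with multiplicities. For a cocharacter of $\bH$ we define $\rho_\h(\mu)$ in the same way and put
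\[\kappa(\mu):=\rho_\g(\mu)-2\rho_\h(\mu).\]
We call $\mu$ \emph{critical} if $\kappa(\mu)=0$. The three functions are even in $\mu$.
\end{definition}

A torus is \emph{$\theta$-split} if $\theta$ acts on it by inversion.

\begin{definition}\label{defN}
The pair satisfies \emph{condition} (N) if the following holds over $\bar F$.
\begin{enumerate}
\item We have $\kappa(\mu)\geq0$ for every cocharacter $\mu$ of $\bH$.
\item There are a $\theta$-split torus $\bA$, whose centraliser in $\bG$ is a torus, and a Borel subgroup $\bB\supseteq\bA$, such that for every critical $\mu$ some $\bH$-conjugate of $\bQ(\mu)$ contains $\bB$.
\end{enumerate}
\end{definition}

\subsection{Regular elements}

\begin{definition}
An element $g$ of $\bG$ is \emph{regular} if
\[\mathfrak b+\h+\Ad(g)\h=\g\]
holds over $\bar F$ for the Lie algebra $\mathfrak b$ of every Borel subgroup. Otherwise it is \emph{singular}.
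\end{definition}

The singular set is closed because the flag variety is projective. It is stable under $\bH\times\bH$ and under $\operatorname{Aut}(\bar F|F)$.

\begin{lemma}\label{lemCoset}
Assume \textup{(N)}. If $\mu_1$ and $\mu_2$ are critical, then every double coset $\bQ(\mu_1)g\bQ(\mu_2)$ contains a regular element.
\end{lemma}

\begin{proof}
We first find a regular element in $\bA$. Let $\bT$ be the centraliser of $\bA$, and choose $a\in\bA$ with $\beta(a)^2\neq1$ for all non-zero weights $\beta$ of $\bA$ on $\g$. If $X$ has weight $\beta$, then $\theta X$ has weight $-\beta$, and $\h+\Ad(a)\h$ contains
\[X+\theta X\quad\text{and}\quad\beta(a)X+\beta(a)^{-1}\theta X.\]
Hence it contains all root spaces of $\bT$. Let $\mathbf U$ be the unipotent radical of a Borel subgroup containing $\bT$. By the Bruhat decomposition every Borel subgroup contains $u\bT u^{-1}$ for some $u\in\mathbf U$. For $X\in\mathfrak t$ we have $\Ad(u)X\in X+\mathfrak u$. So $a$ is regular.

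Choose $h_i\in\bH$ with $h_i\bQ(\mu_i)h_i^{-1}\supseteq\bB$. The set $h_1\bQ(\mu_1)g\bQ(\mu_2)h_2^{-1}$ is a union of Bruhat cells of $\bB$. Its closure therefore contains $\bB$, and in particular $a$. The regular set is open and $\bH$-biinvariant, and the lemma follows.
\end{proof}

\begin{notation}\label{notD}
The ideal of the functions in $F[\bG]$ which vanish on the singular set is generated by a finite dimensional subspace stable under $H\times H$. We fix a basis $D_1,\ldots,D_r$ of such a subspace and put $|D(g)|:=\max_i|D_i(g)|$. The common zeros of the $D_i$ are the singular elements. For $h,h'$ in a compact subset of $H$ we have
\begin{equation}\label{eqD}
|D(hgh')|\ll|D(g)|.
\end{equation}
\end{notation}

\subsection{Examples}

\begin{proposition}\label{propEx}
Condition \textup{(N)} holds for every Galois pair. In characteristic different from two it also holds for every pair which becomes one of the following over $\bar F$, up to the components of $\bH$:
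\[(\mathbf{GL}_{2n},\mathbf{GL}_n\times\mathbf{GL}_n),\quad(\mathbf{SO}_{2n+k},\mathbf{SO}_{n+k}\times\mathbf{SO}_n)\ \text{ with }k\in\{0,1,2\},\]
\[(\mathbf{GL}_n,\mathbf O_n),\quad(\mathbf{Sp}_{2n},\mathbf{GL}_n).\]
\end{proposition}

\begin{proof}
We work over $\bar F$. For real tuples $x$ of length $n+k$ and $y$ of length $n$ put $a(t):=\#\{i\mid x_i>t\}$ and $b(t):=\#\{j\mid y_j>t\}$. Counting the pairs of entries which are separated by $t$ gives
\begin{equation}\label{eqE}
\mathcal E(x,y):=\sum_{i,j}|x_i-y_j|-\sum_{i<j}|x_i-x_j|-\sum_{i<j}|y_i-y_j|=\int_{\mathbb R}(a-b)(a-b-k)\,dt.
\end{equation}

\textbf{Case 1:} For a Galois pair we have $\bG=\bH\times\bH$ and $\kappa=0$. Let $\bT_0\subseteq\bB_0$ be a maximal torus and a Borel subgroup of $\bH$. We take $\bA=\{(t,t^{-1})\mid t\in\bT_0\}$ and $\bB=\bB_0\times\bB_0$.

\textbf{Case 2:} Let $\bG=\mathbf{GL}(V_1\oplus V_2)$, and let $x$ and $y$ be the weights of $\mu$ on $V_1$ and $V_2$. Then $\kappa(\mu)=\mathcal E(x,y)=\int(a-b)^2$. This is non-negative, and it vanishes only if $x$ is a permutation of $y$.Write $V_1\oplus V_2$ as a sum of planes $W_1,\ldots,W_n$, each spanned by a line of $V_1$ and a line of $V_2$. Let $\bA$ be the product of one dimensional $\theta$-split tori of the groups $\mathbf{SL}(W_i)$. Let $\bB\supseteq\bA$ stabilise all $W_1\oplus\cdots\oplus W_i$. A critical $\mu$ is $\bH$-conjugate to a cocharacter which acts on the $W_i$ by scalars with non-increasing weights. The parabolic subgroup of the latter contains $\bB$.

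\textbf{Case 3:} Let $\bG=\mathbf{SO}(V_1\oplus V_2)$ with $n\geq1$. We have $\h=\Lambda^2V_1\oplus\Lambda^2V_2$ and $\g/\h=V_1\otimes V_2$. The tuples $x$ and $y$ of weights are symmetric about $0$. Hence $2\kappa(\mu)=\mathcal E(x,y)+\sum|x_i|+\sum|y_j|$, and \eqref{eqE} gives
\[\kappa(\mu)=\int_0^\infty\bigl((a-b)(a-b-k+1)+2b\bigr)\,dt.\]
The integrand is non-negative because $a-b$ is an integer and $|k-1|\leq1$. For $k\leq1$ it vanishes only if $a=b=0$, so only $\mu=0$ is critical. For $k=2$ it vanishes only if $b=0$ and $a\leq1$. Then $\bQ(\mu)$ is $\bG$ or the stabiliser of an isotropic line of $V_1$, and these lines form one $\bH$-orbit.

We take $\bA=\prod\mathbf{SO}(W_i)$ for $n$ mutually orthogonal non-degenerate planes, each spanned by a line of $V_1$ and a line of $V_2$. Its centraliser is the torus $\bA\times\mathbf{SO}_k$. For $k=2$ this torus stabilises an isotropic line of $V_1$, and we choose $\bB$ in the stabiliser of that line.

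\textbf{Case 4:} For $(\mathbf{GL}_n,\mathbf O_n)$ we get $\kappa(\mu)=\sum|x_i|$, where $x$ is the tuple of weights on the standard representation of $\bH$. For $(\mathbf{Sp}_{2n},\mathbf{GL}_n)$ we get $\kappa(\mu)=\frac12\mathcal E(x,-x)+\sum|x_i|$. In both cases $\kappa$ is positive on non-zero cocharacters, and there is a $\theta$-split maximal torus.
\end{proof}

\section{Spherical characters}

\subsection{The function $\Xi$}

\begin{notation}
We fix maximal $F$-split tori $\bS_H$ of $\bH$ and $\bS\supseteq\bS_H$ of $\bG$, a norm $|\cdot|$ on $X_*(\bS)\otimes\mathbb R$, and a closed embedding $\bG\subseteq\mathbf{GL}_N$ under which $\bS$ is diagonal. Let $\|g\|$ be the largest absolute value of an entry of $g$ or $g^{-1}$. For $n\geq1$ put
\[\Gamma_n:=G\cap(1+\varpi^n\mathrm M_N(o_F)),\qquad H(n):=\{h\in H\mid\log\|h\|\leq n\}.\]
\end{notation}

The groups $\Gamma_n$ are normal in $\Gamma_1$. For $g\in G$ and $\mu\in X_*(\bS)$ one reads off from the matrix entries that
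\begin{equation}\label{eqConj}
g\Gamma_{n+2\log\|g\|}g^{-1}\subseteq\Gamma_n,\qquad
\mu(\varpi)\bigl(Q(\mu)\cap\Gamma_n\bigr)\mu(\varpi)^{-1}\subseteq Q(\mu)\cap\Gamma_n.
\end{equation}
In the same way, for $u$ in a compact subset of the unipotent radical of $Q(\mu)$,
\begin{equation}\label{eqContr}
\mu(\varpi)^ju\mu(\varpi)^{-j}\in\Gamma_n\quad\text{if }j\geq n+C.
\end{equation}

Let $\Bd$ be the Bruhat--Tits building of $\bG$ over $F$ and $\Bd^1$ the enlarged building \cite{BT}. We fix a special point $o$ of the apartment of $\bS$ in $\Bd^1$, with stabiliser $K$, and we also write $o$ for its image in $\Bd$. The action of $G$ on $\Bd^1$ is proper and cocompact. The functions $1+\dist(o,go)$ and $1+\log\|g\|$ are bounded by multiples of each other.

Two points $z,z'$ of $\Bd^1$ have a difference vector in $X_*(\bS)\otimes\mathbb R$, well defined up to the Weyl group. Let $R(z,z')$ be the value of $\rho_\g$ on it. The function $R$ is $G$-invariant, Lipschitz in both variables, and proportional to the distance on every segment.

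We use the following standard properties of Harish-Chandra's function $\Xi$ of $G$. They hold in every characteristic; see \cite[\S\S I.1, II.1]{Wa}. The function is $K$-biinvariant, we have $0<\Xi(g)=\Xi(g^{-1})\leq1$, and
\begin{gather}
\int_K\Xi(xky)\,dk=\Xi(x)\Xi(y),\qquad\Xi(xgy)\ll\|x\|^C\|y\|^C\,\Xi(g),\label{eqXi1}\\
q^{-R(o,go)/2}\ll\Xi(g)\ll(1+\log\|g\|)^d\,q^{-R(o,go)/2},\label{eqXi2}\\
\int_{\log\|g\|\leq n}\Xi(g)^2\,dg\ll n^d.\label{eqXi3}
\end{gather}

\subsection{Tempered linear forms}

\begin{definition}\label{defTemp}
Let $(\pi,V)$ be a smooth representation of $G$ and $\chi$ a smooth unitary character of $H$. A form $\lambda\in\Hom_H(\pi,\chi)$ is \emph{tempered} if for every $v\in V$ there are $C$ and $d$ with
\[|\lambda(\pi(g)v)|\leq C(1+\log\|g\|)^d\,\Xi(\tau(g))^{1/2}\quad\text{for all }g\in G.\]
\end{definition}

This is the usual growth condition of harmonic analysis on $H\backslash G$; compare \cite{DH}.

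\begin{assumption}\label{assRep}
We fix a smooth representation $(\pi,V)$ of finite length with contragredient $(\tilde\pi,\tilde V)$. We also fix tempered forms $\lambda\in\Hom_H(\pi,\chi)$ and $\lambda'\in\Hom_H(\tilde\pi,\chi')$.
\end{assumption}

Since $\pi$ is admissible, $V$ is the space of smooth vectors of the full dual $\tilde V^*$. Measures of compact support act on $\tilde V^*$ by transposition, and we denote this action by $\pi$ too.

\begin{definition}
The \emph{spherical character} of $(\lambda,\lambda')$ is the distribution
\[\Theta(f):=\lambda(\pi(f)\lambda'),\qquad f\in C_c^\infty(G).\]
\end{definition}

\section{The Bruhat--Tits building}

\subsection{Fixed points of the involution}

The next lemma replaces the polar decomposition of Benoist and Oh \cite{BO}, and it includes characteristic two.

\begin{lemma}\label{lemMid}
For $n\geq1$ and $x\in G$ with $\log\|x\|\leq n$ we have
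\[\Xi(\tau(x))^{1/2}\ll n^d\int_{H(Cn)}\Xi(hx)\,dh.\]
\end{lemma}

\begin{proof}
The involution acts affinely on $\Bd^1$, with $\theta(gz)=\theta(g)\theta(z)$. It fixes the midpoint $m$ of $xo$ and $\theta(xo)$. Write $m=gz$ with $z$ in a fixed compact set. Then $\tau(g)z=\theta(z)$, so $\tau(g)$ lies in a fixed compact set. By remark \ref{remProper} there is an $h\in H$ with $\dist(hm,o)\leq C$. From $\dist(o,m)\ll n$ we get $h\in H(Cn)$.

We have $\tau(hx)=\tau(x)$, and $hm$ is the midpoint of $hxo$ and $\theta(hxo)$. Hence, up to bounded errors,
\[R(o,\tau(x)o)=R(\theta(hxo),hxo)=2R(hm,hxo)=2R(o,hxo).\]
Now \eqref{eqXi2} gives $\Xi(\tau(x))^{1/2}\ll n^d\,\Xi(hx)$. The value $\Xi(hx)$ does not change if $h$ is replaced by an element of $(H\cap K)h$, and the assertion follows.
\end{proof}

\subsection{Fixed points of congruence subgroups}

\begin{notation}
Let $\mathbf P\supseteq\bS$ be a minimal parabolic $F$-subgroup with set of simple roots $\Delta$. For $\alpha\in\Delta$ choose $\omega_\alpha\in X_*(\bS)$ which is positive on $\alpha$ and zero on the other simple roots. Put $t_\alpha:=\omega_\alpha(\varpi^{-1})$. Let $S^+$ be the set of all $a=\prod t_\alpha^{j_\alpha}$ with $j_\alpha\geq0$, and write $l(a):=\sum j_\alpha$.
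\end{notation}

A closed sector with vertex $o$ meets every $K$-orbit in $\Bd$. So there is a finite set $Y$ of facets of the apartment of $\bS$ such that every facet of $\Bd$ has the form
\[kay,\qquad k\in K,\ a\in S^+,\ y\in Y.\]
The set $Y$ contains a chamber. Choose $n_0$ such that $\Gamma_{n_0}$ lies in $K$ and fixes all members of $Y$ pointwise. For $n\geq n_0$ let $\Sigma_n$ be the fixed point set of $\Gamma_n$ in $\Bd$. It is convex and $\Gamma_1$-stable. It is a subcomplex because $\Gamma_n$ preserves types.

\begin{lemma}\label{lemBall}
\begin{enumerate}
\item If $n\geq C(1+l(a))$, then $kay\subseteq\Sigma_n$.
\item If $kay\subseteq\Sigma_n$, then $l(a)\leq Cn$. In particular $\Sigma_n$ is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{eqConj} and $\log\|ka\|\ll1+l(a)$.

For the second, note that $\Gamma_{n+C}$ fixes $ay$. For $\alpha\in\Delta$ fix an element $u\neq1$ of the root group of $-\alpha$. By \eqref{eqContr} there is a $j\leq n+C$ such that $t_\alpha^jut_\alpha^{-j}$ fixes $ay$. Thus $u$ fixes $t_\alpha^{-j}ay$. The points of the apartment of $\bS$ fixed by $u$ form a half-apartment with a wall parallel to $\ker\alpha$. This half-apartment is mapped into itself by $t_\alpha^{-1}$. Therefore the exponent of $t_\alpha$ in $a$ is at most $j+C$.
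\end{proof}

\subsection{Support projections}

For every level $e\geq0$ Schneider and Stuhler attach to each facet $\sigma$ of $\Bd$ a compact open subgroup $U_\sigma=U_\sigma^{(e)}$ of $G$; see \cite[I.2]{SS}. We need the following properties.
\begin{itemize}
\item We have $U_{g\sigma}=gU_\sigma g^{-1}$. For fixed $\sigma$ and varying $e$ the groups form a neighbourhood basis of $1$.
\item If $\sigma$ lies in the apartment of $\bS$, then $U_\sigma$ is the product, in any order, of its intersections with the centraliser of $\bS$ and with the root groups of the non-divisible roots. The intersection with the root group of $\beta$ is mapped into itself under conjugation by any $t\in S$ with $|\beta(t)|\leq1$.
\end{itemize}
We fix $e$ so large that $V$ and $\tilde V$ are generated by their $U_o$-fixed vectors, and we put
\[e_\sigma:=e_{U_\sigma},\qquad u_n:=\sum_{\sigma\subseteq\Sigma_n}(-1)^{\dim\sigma}e_\sigma.\]
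The following theorem holds for every finite convex subcomplex.

\begin{theorem}[{\cite[\S2.2 and theorem 2.12]{MS1}}]\label{thmMS}
The operator $u_n$ on $V$ is idempotent. Its image is $\sum_xe_xV$ and its kernel is $\bigcap_x\ker e_x$, where $x$ runs over the vertices of $\Sigma_n$.
\end{theorem}

In particular every vector of $V$ is fixed by $u_n$ for large $n$. We need a linear bound for $n$. Similar stabilisation statements are proved in \cite{MS2} and \cite{BKV}.

\begin{lemma}\label{lemSupp}
If $m\geq1$ and $n\geq Cm$, then $u_n$ is the identity on $V^{\Gamma_m}$.
\end{lemma}

\begin{proof}
Let $v\in V^{\Gamma_m}$ and $w:=v-u_nv$. The operator $u_n$ commutes with $\Gamma_1$, so $w$ is fixed by $\Gamma_m$. Further $e_xw=0$ for all vertices $x$ of $\Sigma_n$. We show that $e_xw=0$ for every vertex $x=kay$, by induction on $l(a)$. Then $u_{n'}w=0$ for all $n'$, and $w=0$ follows.

Let $C_1$ be a large constant. If all exponents of $a$ are at most $m+C_1$, then $x\in\Sigma_n$ by lemma \ref{lemBall}. Otherwise $a=t_\alpha a'$, where the exponent of $t_\alpha$ in $a'\in S^+$ is at least $m+C_1$. Put $x':=ka'y$ and $U:=U_{a'y}$. Let $M$ be the centraliser of $\omega_\alpha$, and let $N^\pm$ be the unipotent radical of $Q(\pm\omega_\alpha)$. Then
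\[U=(U\cap N^+)(U\cap M)(U\cap N^-).\]
The first two factors lie in $t_\alpha Ut_\alpha^{-1}=U_{ay}$. The third factor is $a'(U_y\cap N^-)a'^{-1}$. By \eqref{eqContr} and \eqref{eqConj} its conjugate by $k$ lies in $\Gamma_m$ if $C_1$ is large enough. Thus
\[U_{x'}=(U_{x'}\cap U_x)(U_{x'}\cap\Gamma_m),\]
and therefore $e_xw=e_xe_{x'}w$. This vanishes by the induction hypothesis.
\end{proof}

\section{Two lemmas on analytic maps}

In this section $T$ and $M$ are compact $F$-analytic manifolds. The manifold $M$ carries a measure which in local coordinates is a locally constant multiple of the Haar measure. The Haar measure of a compact open subgroup of the $F$-points of a smooth group is an example. Both lemmas are of a standard type. We prove them because we need uniformity in $T$ and every characteristic.

\begin{lemma}\label{lemSub}
Let $f\colon T\times M\to F^r$ be analytic. Assume that no $f(t,\cdot)$ vanishes on a non-empty open set. Then there are $C$ and $c$ such that for all $t$ and all $0<\varepsilon\leq1$
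\[\vol\{x\in M\mid\max_i|f_i(t,x)|\leq\varepsilon\}\leq C\varepsilon^c.\]
\end{lemma}

\begin{proof}
By compactness it is enough to work near one point $(t_0,x_0)$, and we may assume that $f$ vanishes there. Some $f_i(t_0,\cdot)$ has a non-zero power series at $x_0$. As $F$ is infinite, after a linear change of the coordinates on $M$ its restriction to the first axis is non-zero. By the Weierstrass preparation theorem, $f_i$ is near $(t_0,x_0)$ a unit times a monic polynomial of some degree $s\geq1$ in the first coordinate.

A monic polynomial of degree $s$ has absolute value at most $\varepsilon$ only within distance $\varepsilon^{1/s}$ of a root in $\bar F$. The points of $F$ with this property form a set of volume $\ll\varepsilon^{1/s}$. Fubini's theorem finishes the proof.
\end{proof}

\begin{lemma}\label{lemPush}
Let $\Psi\colon T\times M\to G$ be analytic, and fix finite systems of compact charts. Let $t\in T$ and let $\nu\geq0$ be an integer. Assume that at every point of $M$ the differential of $\Psi(t,\cdot)$ has a minor of size $\dim\bG$ and of absolute value at least $q^{-\nu}$. Then the image of the measure of $M$ under $\Psi(t,\cdot)$ is left $\Gamma_m$-invariant for $m\geq2\nu+C$. The constant $C$ does not depend on $t$ and $\nu$.
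\end{lemma}

\begin{proof}
We subdivide and rescale the charts, which changes $\nu$ by a bounded amount. So we may assume that $T$ and $M$ are unit polydiscs, and that $\Psi$ maps into a chart $o_F^{\,s}$ of $G$ and is given by restricted power series over $o_F$. We may also assume that the measures on the charts are multiples of the Haar measures.

Cut $M$ into balls of radius $q^{-\nu-1}$. On each ball one minor has absolute value at least $q^{-\nu}$ throughout. Fix the coordinates which do not belong to this minor. We get a map $\psi$ in $s$ variables, with Jacobian matrix $J$ at a centre $x$. On $\varpi^{\nu+1}o_F^{\,s}$ the map
\[z\mapsto J^{-1}(\psi(x+z)-\psi(x))\]
differs from the identity by a map with Lipschitz constant at most $q^{-1}$. Hence it is an isometric bijection of this lattice and preserves the Haar measure.

So $\psi$ maps the Haar measure of its ball to a Haar measure on a coset of $J\varpi^{\nu+1}o_F^{\,s}$. This lattice contains $\varpi^{2\nu+1}o_F^{\,s}$. After integration over the fixed coordinates and summation over the balls, the image measure has a density which is constant on balls of radius $q^{-2\nu-1}$. Left multiplication by $\Gamma_m$ changes the coordinates by $\ll q^{-m}$, and the lemma follows.
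\end{proof}

\section{Local integrability}

\begin{theorem}\label{thmMain}
Under assumptions \ref{assPair} and \ref{assRep} and condition \textup{(N)}, the distribution $\Theta$ is given by a locally integrable function. This function is locally constant on the regular set. For every compact $\Omega\subseteq G$ it lies in $L^p(\Omega)$ for some $p>1$.
\end{theorem}

We fix a compact $K$-biinvariant set $\Omega$. For $n\geq n_0$ we define the locally constant function
\[\Theta_n(g):=\lambda\bigl(u_n\pi(g)\lambda'\bigr).\]
Let $f\in C_c^\infty(G)$. By theorem \ref{thmMS} we have for all large $n$
\begin{equation}\label{eqLimit}
\int_Gf(g)\Theta_n(g)\,dg=\lambda(u_n\pi(f)\lambda')=\Theta(f).
\end{equation}
The three lemmas below show that the $\Theta_n$ converge in $L^p(\Omega)$.

\subsection{Stabilisation on the regular set}

\begin{lemma}\label{lemStab}
There is a $c>0$ such that for all large $n$ the functions $\Theta_{n+1}$ and $\Theta_n$ agree at every $g\in\Omega$ with $|D(g)|>q^{-cn}$.
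\end{lemma}

\begin{proof}
Choose $n_1$ such that $\Gamma_{n_1}$ lies in $U_y$ for all $y\in Y$, its $K$-conjugates lie in $\Gamma_1$, and $\chi$ and $\chi'$ are trivial on $H_0:=H\cap\Gamma_{n_1}$. Put $P_0:=P\cap\Gamma_{n_1}$ and
\[v_g:=e_{H_0}\pi(g)\lambda'\in\tilde V^*.\]
The form $\lambda$ is $H_0$-invariant and $u_n$ commutes with $H_0$. Hence $\Theta_n(g)=\lambda(u_nv_g)$. Assume $|D(g)|\geq q^{-\nu}$ with $\nu\geq1$. We show that $v_g$ is fixed by $\Gamma_m$ for some $m\leq C\nu$. Then $v_g\in V^{\Gamma_m}$, and lemma \ref{lemSupp} gives $\Theta_n(g)=\lambda(v_g)$ for all $n\geq C\nu$, which is the assertion.

\textbf{Step 1:} For $(k,g)\in K\times\Omega$ consider the map
\[P_0\times H_0\times H_0\to G,\qquad(b,h,h')\mapsto kbk^{-1}hgh'.\]
Up to isomorphisms which vary in compact sets, its differential is
\[L_{x,g}\colon\mathfrak p\oplus\h\oplus\h\to\g,\qquad(X_1,X_2,X_3)\mapsto\Ad(x)X_1+X_2+\Ad(g)X_3,\]
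with $x=h^{-1}k$. The minors of size $\dim\bG$ of $L_{x,g}$ are elements of $F[\bG\times\bG]$. If they all vanish at $(x,g)$, then $g$ is singular. By the Nullstellensatz a power of each $D_i(g)$ lies in the ideal which they generate. So for $x$ and $g$ in compact sets some minor has absolute value $\gg|D(g)|^C$. By lemma \ref{lemPush} there is an $m\leq C\nu$ such that the measure
\[\eta_k:=e_{kP_0k^{-1}}*e_{H_0}*\delta_g*e_{H_0}\]
satisfies $e_{\Gamma_m}*\eta_k=\eta_k$ for all $k\in K$. Here $\delta_g$ is the Dirac measure.

\textbf{Step 2:} By \eqref{eqConj} we have $a^{-1}P_0a\subseteq P_0\subseteq U_y$ for $a\in S^+$ and $y\in Y$. Thus $kP_0k^{-1}\subseteq U_{kay}$. It follows that $\tilde V$ is spanned by vectors $\tilde v$ each of which is fixed by some group $kP_0k^{-1}$. This group normalises $\Gamma_m$, so it also fixes $e_{\Gamma_m}\tilde v$. We obtain
\[\langle e_{\Gamma_m}v_g,\tilde v\rangle=\langle\pi(\eta_k)\lambda',e_{\Gamma_m}\tilde v\rangle=\langle\pi(\eta_k)\lambda',\tilde v\rangle=\langle v_g,\tilde v\rangle.\]
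Hence $v_g$ is fixed by $\Gamma_m$.
\end{proof}

\subsection{A majorant}

\begin{notation}
For $n\geq1$ we put
\[I_n(g):=\int_{H(n)}\int_{H(n)}\Xi(h_1gh_2)\,dh_1\,dh_2.\]
\end{notation}

\begin{lemma}\label{lemMaj}
For $g\in\Omega$ we have $|\Theta_n(g)|\ll n^dI_{Cn}(g)$.
\end{lemma}

\begin{proof}
By lemma \ref{lemBall} we can write each facet of $\Sigma_n$ as $\sigma=x_\sigma y$, with $y\in Y$ and $\log\|x_\sigma\|\leq Cn$. Fix dual bases $(v_i)$ and $(\tilde v_i)$ of the finite dimensional spaces $V^{U_y}$ and $\tilde V^{U_y}$. Then
\[\lambda(e_\sigma\pi(g)\lambda')=\sum_i\lambda(\pi(x_\sigma)v_i)\,\lambda'(\tilde\pi(g^{-1}x_\sigma)\tilde v_i).\]
We apply definition \ref{defTemp} and lemma \ref{lemMid} to both factors. For fixed $y$ the cosets $x_\sigma\Gamma_{n_0}$ are disjoint, so the sum over $\sigma$ is bounded by an integral:
\[|\Theta_n(g)|\ll n^d\int_{H(Cn)}\int_{H(Cn)}\int_{\log\|x\|\leq Cn}\Xi(h_1x)\,\Xi(h_2^{-1}g^{-1}x)\,dx\,dh_1\,dh_2.\]
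In the inner integral we replace $x$ by $h_1^{-1}x$. We enlarge the domain to a left $K$-invariant set $B$ on which $\log\|x\|\ll n$. With $z:=(h_1gh_2)^{-1}$, the formulas \eqref{eqXi1} and \eqref{eqXi3} give
\[\int_B\Xi(x)\Xi(zx)\,dx=\Xi(z)\int_B\Xi(x)^2\,dx\ll n^d\,\Xi(h_1gh_2).\qedhere\]
\end{proof}

\subsection{The mass near the singular set}

\begin{lemma}\label{lemMass}
For every $c_1>0$ there is a $c>0$ such that
\[\int_{g\in\Omega,\ |D(g)|\leq q^{-c_1n}}I_n(g)\,dg\ll q^{-cn}.\]
\end{lemma}

\begin{proof}
We may assume that $n$ is large. By the Cartan decomposition there is a compact open subset $\Omega_H$ of $H$ such that the sets $\Omega_H\mu(\varpi)\Omega_H$, with $\mu\in X_*(\bS_H)$, cover $H$. Their volumes are $\ll q^{\rho_\h(\mu)}$; see \cite[\S I.1]{Wa}. Only those with $|\mu|\leq Cn$ meet $H(n)$.

The outer factors $\Omega_H$ in $\Xi(h_1gh_2)$ change its value by a bounded factor. We absorb the inner ones into $g$. By \eqref{eqD} this only enlarges $\Omega$ and decreases $c_1$. Put $\Omega_n:=\{g\in\Omega\mid|D(g)|\leq q^{-c_1n}\}$ and
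\[J(\mu_1,\mu_2):=q^{\rho_\h(\mu_1)+\rho_\h(\mu_2)}\int_{\Omega_n}\Xi(\mu_1(\varpi)g\mu_2(\varpi))\,dg.\]
The number of pairs with $|\mu_i|\leq Cn$ is polynomial in $n$. So it is enough to prove $J(\mu_1,\mu_2)\ll n^dq^{-cn}$ for them. Write $s:=\kappa(\mu_1)+\kappa(\mu_2)\geq0$.

\textbf{Step 1:} The set $\Omega$ is a finite union of cosets $Kg_0$. Hence \eqref{eqXi1} and \eqref{eqXi2} give
\begin{equation}\label{eqTriv}
J(\mu_1,\mu_2)\leq q^{\rho_\h(\mu_1)+\rho_\h(\mu_2)}\int_\Omega\Xi(\mu_1(\varpi)g\mu_2(\varpi))\,dg\ll n^dq^{-s/2}.
\end{equation}

\textbf{Step 2:} Assume that $\mu_1$ and $\mu_2$ are critical. Put
\[M:=(Q(\mu_1)\cap\Gamma_{n_0})\times(Q(-\mu_2)\cap\Gamma_{n_0}).\]
Only finitely many groups $M$ occur. By \eqref{eqConj} and $\Gamma_{n_0}\subseteq K$, the integrand of $J$ is invariant under $g\mapsto b_1gb_2$ for $(b_1,b_2)\in M$. So is the set $\Omega$.

A non-empty open subset of $M$ is Zariski dense in the smooth connected group $\bQ(\mu_1)\times\bQ(-\mu_2)$. Since $-\mu_2$ is critical, lemma \ref{lemCoset} shows that for every $g$ the functions $D_i(b_1gb_2)$ do not all vanish on such a subset. Lemma \ref{lemSub} with $T=\Omega$ gives
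\[e_M\{(b_1,b_2)\mid b_1gb_2\in\Omega_n\}\ll q^{-c_2n}\]
for some $c_2>0$, uniformly in $g\in\Omega$. We average the characteristic function of $\Omega_n$ over $M$ and use the second inequality of \eqref{eqTriv}. This yields
\begin{equation}\label{eqCrit}
J(\mu_1,\mu_2)\ll n^dq^{-c_2n}.
\end{equation}

\textbf{Step 3:} Let $\mu_1$ and $\mu_2$ be arbitrary. The space $X_*(\bS_H)\otimes\mathbb R$ is a finite union of rational simplicial cones on which $\kappa$ is linear and non-negative. Write $\mu_i=\sum r_j\xi_j$ with $r_j\geq0$, where the $\xi_j$ are integral generators of such a cone. Put
\[\mu_i^0:=\sum_{\kappa(\xi_j)=0}\lfloor r_j\rfloor\xi_j.\]
Then $\mu_i^0$ is critical, $|\mu_i^0|\ll n$, and $|\mu_i-\mu_i^0|\ll1+\kappa(\mu_i)$. The function $\rho_\h$ is Lipschitz. So \eqref{eqXi1} and \eqref{eqCrit} give a constant $C_2$ with
\begin{equation}\label{eqNear}
J(\mu_1,\mu_2)\ll q^{C_2s}J(\mu_1^0,\mu_2^0)\ll n^dq^{C_2s-c_2n}.
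\end{equation}
If $s\leq c_2n/(2C_2)$ we apply \eqref{eqNear}, and otherwise we apply \eqref{eqTriv}.
\end{proof}

\begin{proof}[Proof of theorem \ref{thmMain}]
By lemma \ref{lemStab}, for large $n$ the difference $\Theta_{n+1}-\Theta_n$ vanishes on $\Omega$ outside the set where $|D|\leq q^{-cn}$. Lemmas \ref{lemMaj} and \ref{lemMass} give
\[\|\Theta_{n+1}-\Theta_n\|_{L^1(\Omega)}\ll q^{-cn}.\]
We have $\Xi\leq1$ and $\vol H(n)\ll q^{Cn}$, so lemma \ref{lemMaj} also gives $|\Theta_n|\ll q^{Cn}$ on $\Omega$. Hence
\[\|\Theta_{n+1}-\Theta_n\|_{L^p(\Omega)}^p\ll q^{(C(p-1)-c)n},\]
and the $\Theta_n$ converge in $L^p(\Omega)$ if $p>1$ is close to $1$. By \eqref{eqLimit} the limit represents $\Theta$ on $\Omega$. By lemma \ref{lemStab} the sequence is stationary on a neighbourhood of every regular point, so the limit is locally constant there. Every compact set lies in a set $\Omega$, and the theorem follows.
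\end{proof}

\section{Summary of the results}

We collect what has been proved in one statement. The notion of a tempered form is given in definition \ref{defTemp}.

\begin{theorem}
Let $F$ be a non-Archimedean local field, and let $(\bG,\bH)$ be one of the following symmetric pairs.
\begin{enumerate}
\item[(a)] The pair $(\Res_{E|F}\bH_E,\bH)$, where $\bH$ is any connected reductive group, $E|F$ is a separable quadratic extension, and the characteristic is arbitrary.
\item[(b)] An $F$-form of $(\mathbf{GL}_{2n},\mathbf{GL}_n\times\mathbf{GL}_n)$, $(\mathbf{GL}_n,\mathbf O_n)$, $(\mathbf{Sp}_{2n},\mathbf{GL}_n)$ or $(\mathbf{SO}_{2n+k},\mathbf{SO}_{n+k}\times\mathbf{SO}_n)$ with $k\in\{0,1,2\}$, where the characteristic is not two.
\end{enumerate}
Let $\pi$ be a smooth representation of $G$ of finite length, let $\chi$ and $\chi'$ be smooth unitary characters of $H$, and let $\lambda\in\Hom_H(\pi,\chi)$ and $\lambda'\in\Hom_H(\tilde\pi,\chi')$ be tempered. Then the spherical character $\Theta$ of $(\lambda,\lambda')$ has the following properties.
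\begin{enumerate}
\item It is a locally integrable function on $G$ which is locally constant on the regular set.
\item On every compact set it lies in $L^p$ for some $p>1$.
\item It is determined by its restriction to the $F$-points of any non-empty Zariski open subset of $\bG$.
\end{enumerate}
\end{theorem}

The first two assertions are theorem \ref{thmMain} combined with proposition \ref{propEx}. The third follows from the first, because the $F$-points of a proper closed subvariety of $\bG$ form a set of measure zero.

\end{document}
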